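\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Br}{\mathfrak B}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Dall}{\mathcal D_{\mathrm{all}}}
\newcommand{\Vh}{V_{\mathrm h}}
\newcommand{\poly}{m^{O(1)}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\SO}{SO}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
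\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\title{Crystallization of hard spheres in dimensions 8 and 24}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hard sphere model has a phase transition in $\R^8$ and in $\R^{24}$. At every sufficiently large activity there is a periodic Gibbs measure whose particles lie close to a slightly rescaled $E_8$ or Leech lattice, so translation and rotation symmetry are both broken. Vacancies, dislocations and grain boundaries are all allowed. We compare hard spheres with a convex elastic model and remove the discrepancies between the two by an exact recursion over length scales. The recursion is controlled by a Peierls bound, which combines optimal transport with the functions that solve the sphere packing problem in these dimensions.
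\end{abstract}
\maketitle

\section{Introduction}

The hard sphere model at activity $\lam>0$ in a bounded region of $\R^d$ is a Poisson process of intensity $\lam$ conditioned to have no two points at distance less than $1$. A \emph{Gibbs measure} is a law on point sets in all of $\R^d$ whose conditional distribution in each bounded region, given the points outside, is of this form. Gibbs measures exist at every activity. The model has a \emph{phase transition} if at some activity there is more than one.

Most rigorous work concerns the absence of a transition. Let $v_d$ be the volume of the unit ball. Uniqueness was proved for $\lam<1/(ev_d)$ by Groeneveld~\cite{Gro}, for $\lam<1/v_d$ by Meeron~\cite{Mee}, and for $\lam<e/v_d$ by Michelen and Perkins~\cite{MP1}. In~\cite{MP2}, the starting point of this paper, Michelen and Perkins replaced $v_d$ by a smaller potential-weighted connective constant. The best Euclidean bounds are now those of G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJ}.

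Simulations going back to Alder and Wainwright~\cite{AW} indicate that hard spheres freeze. Bowen, Michelen and Perkins~\cite{BMP} recently proved non-uniqueness in the hyperbolic plane. Their argument depends on non-amenability, and they record that the existence of a transition is open in $\R^d$ for every $d\ge2$. Transitions in Euclidean space are known for some other continuum interactions~\cite{Rue,LMP,OAI}. For hard spheres, Ga\'al~\cite{Gaal} proved orientational order for a process that is constrained to be a perturbed lattice, and Richthammer~\cite{Ric} showed that translation symmetry is never broken in the plane. Giuliani and Theil~\cite{GT} proved positional order in a harmonic lattice model with dislocations.

Here we prove that the unconstrained model crystallizes in two Euclidean dimensions.

\subsection{Crystallization and non-uniqueness}

Throughout, $d\in\{8,24\}$ and $\LL$ is the $E_8$ or Leech lattice, scaled to have minimal distance $1$.

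\begin{theorem}\label{thmMain}
For every $\eta>0$ and every sufficiently large $\lam$ there are $a\in(1-\eta,1+\eta)$ and a hard sphere Gibbs measure on $\R^d$ at activity $\lam$ with the following properties. The measure is invariant under translations by $a\LL$, and each point of $a\LL$ has a particle within distance $\eta$ with probability at least $1-\eta$.
\end{theorem}

\begin{cor}\label{corPT}
The hard sphere model has a phase transition in $\R^8$ and $\R^{24}$. For all large $\lam$ there are uncountably many Gibbs measures. Some are not translation invariant, and some are translation invariant but not rotation invariant.
\end{cor}

Indeed, a translation-invariant packing has a particle in a given ball of radius $\eta$ with probability $O(\eta^d)$. So for small $\eta$ the measure of Theorem~\ref{thmMain} has uncountably many distinct translates. Under their average, most pairs of neighbors point close to a minimal vector of $\LL$.

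The threshold on $\lam$ that the proof gives is enormous, and we learn nothing about the order of the transition. The proof does not apply to $d=3$, where optimal packings are not locally unique.

\subsection{Methods}

The theorems of Viazovska~\cite{Via} and of Cohn, Kumar, Miller, Radchenko and Viazovska~\cite{CKMRV} imply that defects are sparse at high activity. This is not enough for order, since defects are also sparse in a polycrystal with large grains. A long dislocation deforms a volume much larger than its core. To show that it is unlikely, we need the entropy of a deformed crystal, including all its smaller defects, with no error proportional to the volume.

We build an elastic model that agrees with hard spheres on typical configurations and is convex up to a null Lagrangian. The use of the determinant for this purpose comes from work on the Cauchy--Born rule~\cite{FT,CDKM,ABKM}. The stiffness of hard spheres is purely entropic. We extract it from the remainder term in the transport proof of Talagrand's inequality, which was studied by Cordero-Erausquin~\cite{Cor}. Places where the two models disagree become \emph{marks}. An isolated cluster of marks can be removed by resampling a large ball around it, at the price of a tiny smooth change in the elastic energy, and we do this at one scale after another. The hierarchy of clusters is in the spirit of Fr\"ohlich and Spencer~\cite{FS} and G\'acs~\cite{Gacs}.

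Section~\ref{secGeom} contains the geometry and Section~\ref{secRef} the elastic model. Section~\ref{secRec} sets up the recursion, Section~\ref{secPeierls} proves the Peierls bound, and Section~\ref{secConv} completes the proof.

\subsection{Parameters}

The letters $C,c$ denote positive constants depending only on $d$. We then choose large constants $A_0,A_1,A_2,A_3,A_4,w$, in this order, and finally take $\lam$ large. Let $E$ be the set of minimal vectors of $\LL$, and put
\[
\eps=\frac{|E|}{2d\log\lam},\qquad m=\lceil\log\log(1/\eps)\rceil,\qquad R=m^2,\qquad \Lam=\kappa^{-1}=w^{Cm},
\]
where the last constant is fixed by Lemma~\ref{lemAbsorb}. Exponents in $\poly$ may depend on $w$. Thus $\poly\ll\Lam^c$, $\log(1/\eps)\le\Lam$, and $\eps\ll\exp(-\poly)$. We also set $n=\Lam^{A_3}$ and, for $j\ge0$,
\[
T_j=\Lam^{A_1}(j+1)^{A_0},\qquad \ell_j=\Lam^{A_2(j+1)^3},\qquad L_j=\ell_{j+1}/\Lam,\qquad \tau_j=A_4(j+20A_0)^{A_0}\log\Lam .
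\]
Configurations are periodic under $\mathsf L\LL$ for some large $\mathsf L$. Sums and integrals are over one period, which has volume $V$ and contains $N$ points.

\section{The geometry of nearly optimal packings}\label{secGeom}

\subsection{The two lattices}

We use the following facts from~\cite{CS}. The set $E$ is a spherical $4$-design. The group $\Gamma$ of rotations preserving $\LL$ contains $-I$, is transitive on $E$, and commutes only with scalars. The minimal vectors at angle $60^\circ$ to a given one span $\R^d$. The second distance in $\LL$ exceeds $1.2$.

Write $|\LL|$ for the covolume. By~\cite{Via,CKMRV} there is a radial Schwartz function $\mathsf f$ with $\hat{\mathsf f}\ge0$, $\mathsf f(0)=\hat{\mathsf f}(0)/|\LL|>0$, and $\mathsf f(r)\le0$ for $r\ge1$, with equality exactly at the lengths of lattice vectors. Differentiating the Poisson summation formula under dilation gives $|E|\mathsf f'(1)=-d\,\mathsf f(0)$.

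We also use the rigidity estimate of Friesecke, James and M\"uller~\cite{FJM}: on a ball, a period cell, or an annulus of bounded ratio,
\begin{equation}\label{eqFJM}
\min_{O\in\SO(d)}\|\nabla y-O\|_{L^2}\le C\|\dist(\nabla y,\SO(d))\|_{L^2}.
\end{equation}

An \emph{edge} is a pair $e=\{x,z\}$ with $z-x\in E$, and $D_eu=(u_z-u_x)\cdot(z-x)$. We extend maps on $\LL$ affinely over the barycentric subdivision of the Delaunay tessellation, giving the barycenter of each face the mean of the values at its vertices. The simplices containing $x$ form the \emph{cell} of $x$.

\begin{lemma}\label{lemKorn}
For $r\ge C$, every $u:\LL\cap B(0,r)\to\R^d$ is within $Cr^2\max_e|D_eu|$ of an infinitesimal rigid motion.
\end{lemma}
\begin{proof}
Suppose first that $Du=0$ on all of $\LL$, and let $e,e'\in E$ meet at $60^\circ$. The triangular lattice is infinitesimally rigid in its plane, so $e'\cdot\partial_e^2u=0$, where $\partial$ denotes a difference. Hence $\partial_e^2u=0$. Using this for $e$, $e'$ and $e-e'$ gives $\partial_e\partial_{e'}u=0$. So $\partial_eu$ is periodic, and being affine along every minimal direction it is constant. Then $u$ is affine, and its gradient is skew by the design property.

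By linear algebra, $Du=0$ on a large enough ball forces rigidity on any given smaller ball. By the design property, the inward edges at each distant vertex span $\R^d$, so rigidity spreads to the whole of the large ball. This proves the lemma for bounded $r$. Chaining overlapping balls gives the general case.
\end{proof}

By the inverse function theorem, the analogous bound in terms of edge lengths holds for maps that are locally close to rigid motions. By duality, a system of forces on a ball with no net force or torque is a combination of the $D_e$, with coefficients polynomial in the radius.

\subsection{Structures}

Consider a configuration with all distances at least $1-\eps$, and fix constants $r_{**}\gg r_*\gg1$. A point $z\in\R^d$ is \emph{regular} if the configuration can be matched with a congruent copy of $\LL$, moving points by at most $n\eps$, so that all points of both sets in $B(z,r_*)$ are matched. The \emph{holes} are the components of the $3r_{**}$-neighborhood of the non-regular points. Their volume is $\Vh$. Outside the $r_{**}$-neighborhood the matchings give charts modeled on $\LL$ or its mirror image. All constructions below commute with reflections, so we do not distinguish the two.

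The \emph{structure} $G$ of the configuration consists of its vertices, these charts, and the holes, each remembered with its points up to a rigid motion. It defines a length space $\MM$, with the lattice metric on the charted cells and the Euclidean metric elsewhere. A \emph{field} on $G$ is a periodic map $y$ from the vertices to $\R^d$ that places each hole by a rigid motion. It extends continuously to $\MM$. In an expression $\sum_G\int dy$ the shapes of the holes are integrated along with $y$, and symmetry factors are understood. Whether a field is itself a configuration with structure $G$ can be checked locally, because a periodic local homeomorphism $\MM\to\R^d$ is a covering and hence injective.

Suppose a hole-free copy of a lattice annulus $\{\ell<|x|<L\}$ cuts off a bounded piece of $\MM$. To \emph{fill} the piece is to replace it, and its periodic images, by the lattice ball. The inverse operation is \emph{insertion}. For $j=0,1,\dots$, as long as $1000L_j\le\mathsf L$, fill all pieces that contain a hole and are cut off by an annulus with radii $\ell_j,L_j$. We call these pieces the \emph{$j$-cores}, and what is left at the end the \emph{skeleton}.

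A \emph{realization} is a periodic homeomorphism $\Upsilon:\MM\to\R^d$. Its \emph{distortion} is $\sup\dist(\nabla\Upsilon,\SO(d))$. It is \emph{smooth} if $|\nabla^2\Upsilon|\le1/t$ on the middle half of every hole-free lattice ball of radius $t\ge100$. Fix a small constant $c_*$. Among the structures obtainable by filling and insertion, let $\cG$ be those whose skeleton and cores have smooth realizations of distortion at most $c_*$. Here a $j$-core is inserted alone in the infinite lattice, and its realization must be rigid beyond radius $4\ell_j$.

\begin{lemma}\label{lemStruct}
\begin{enumerate}
\item The structure of every configuration lies in $\cG$.
\item Suppose a piece of $G$ is cut off by an annulus with radii $\ell_k,3L_k$, where $1000L_k\le\mathsf L$. Then $G\in\cG$ if and only if the filled structure, and the perfect lattice with this piece inserted, both lie in $\cG$.
\item Every $G\in\cG$ has a realization of distortion at most $2c_*$. Hole-free metric balls and annuli in $\MM$ contain lattice balls and annuli whose radii differ from theirs by at most a factor $2$.
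\end{enumerate}
\end{lemma}
\begin{proof}
(1) Start from the configuration itself. When an $i$-core is filled, extend the current map over the ball of radius $2\ell_i$ by coning. This multiplies the local Lipschitz constant by at most $C$. Take a lattice ball whose radius is comparable to its distance from the remaining holes. The balls filled at level $i$ occupy a fraction at most $C(\ell_i/L_i)^d$ of it. So the mean of $\dist^2(\nabla y,\SO(d))$ there is at most $C(n\eps)^2+\sum_iC^{i+1}(\ell_i/L_i)^d=o(1)$. By~\eqref{eqFJM}, mollifying at the scale of the distance to the holes gives a smooth local homeomorphism of distortion $o(1)$, and hence a realization. For a $j$-core, interpolate to a rigid motion on $2\ell_j<|x|<4\ell_j$.

(2) The filling procedure acts separately on the two sides of the annulus, and has removed the inner holes by level $k$.

(3) Insert the cores in decreasing order of level. Before inserting a $j$-core at $0$, replace $\Upsilon$ by $\Upsilon+\chi(\iota-\Upsilon)$. Here $\iota$ is the rigid motion that best approximates $\Upsilon$ at $0$, and $\chi$ decreases evenly in $\log|x|$ from $1$ at radius $100\ell_j$ to $0$ at radius $\sqrt{\ell_jL_j}$. Inductively $|\nabla^2\Upsilon|\le C/t+C\sum_{i>j}1/\ell_i$ in the middle of hole-free balls of radius $t$. So $\nabla\Upsilon$ is nearly constant on the support of $\chi$, and the distortion grows by at most $C/\log(L_j/\ell_j)$. These increments sum to $o(1)$.

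Balls and annuli are simply connected since $d\ge3$, so their charts combine into a single map to the lattice. Its composition with $\Upsilon^{-1}$ has small distortion. By John's theorem~\cite{John} it is injective and nearly isometric on each ball and each dyadic annulus, which gives the last assertion.
\end{proof}

Let $r(x)\le\mathsf L/100$ be the largest radius of a hole-free lattice ball around $x$. If $\mathrm{cov}_i$ balls of radius $2^i$ are needed to cover the holes, define
\[
\cW(G)=\sum_{0\le i\le\log_2\mathsf L}(i+1)^{10d}(1+\mathrm{cov}_i).
\]
Disregarding the shapes of holes, at most $e^{Ct}$ members of $\cG$ have $\cW\le t$. To see this, specify the unit cubes that meet the holes in a realization, working down through the dyadic scales. Each Whitney cube of the complement lies in a chart. The structure is determined by the transition maps between neighboring charts, which cost $C(i+1)$ bits at scale $2^i$, and by boundedly many bits for each unit cube.

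\subsection{The volume of a defect}

\begin{lemma}\label{lemVolume}
Let $|a-1|\le m^2\eps$. Let $Y$ be a field on $G\in\cG$ that is a genuine configuration within distance $10$ of the holes. Then
\[
V-a^d|\LL|N\ge\frac{2d\,a^{d-1}|\LL|}{|E|}\sum_e(|\nabla_eY|-a)+cn\eps\Vh-C\int\dist^2(\nabla Y,a\SO(d)),
\]
where the sum is over the edges not contained in a hole.
\end{lemma}
\begin{proof}
Delete every vertex that is the center of a ball on which $\dist^2(\nabla Y,a\SO(d))$ has mean above $c_*^2$. By the maximal inequality, the last term pays for the deleted vertices and for anything within bounded distance of them. By~\eqref{eqFJM} on dyadic balls and Lemma~\ref{lemStruct}, $Y$ preserves distances between the remaining vertices up to a factor $1.01$. Let $Z$ be their image, with $N'$ points, and let $\varrho=1/(a^d|\LL|)$. Choose a Schwartz function $\phi\ge0$ with $\phi(0)>0$, with $\hat\phi$ supported near $0$, and with $|\hat\phi|^2\le\hat{\mathsf f}/2$. Expanding the quadratic form of $\mathsf f(\cdot/a)$ at $Z-\varrho$ gives
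\begin{equation}\label{eqLP}
\mathsf f(0)(\varrho V-N')\ge-\sum_{z\ne z'}\mathsf f(|z-z'|/a)+\int|\phi*(Z-\varrho)|^2 .
\end{equation}
Taylor expansion on the edges gives the first and last terms in the lemma. Other pairs contribute nonnegatively, except that close pairs in holes lose at most $Cm^2\eps\Vh$.

It remains to find a gain $cn\eps$ within distance $r_{**}$ of each non-regular point $z$. Suppose both terms in~\eqref{eqLP} are small there. A limit of such configurations, as $r_{**}\to\infty$ and the terms tend to $0$, has all its distances among the zeros of $\mathsf f$ and has $\phi*Z$ constant. As in~\cite[Section 8]{CE}, after rescaling it generates an even lattice. Its density forces that lattice to be unimodular, the constancy of $\phi*Z$ excludes vacancies, and the minimal distance identifies it as $\LL$. So for large $r_{**}$ the configuration is close to a copy of $\LL$ on $B(z,2r_*)$. Since $z$ is not regular, Lemma~\ref{lemKorn} gives an edge there of length at least $1+cn\eps$. This edge contributes $cn\eps$ because $\mathsf f'(1)<0$.
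\end{proof}

\section{A convex reference model}\label{secRef}

\subsection{The Hamiltonian}

Let $\beta_*=C_0w^d$, where $C_0$ is a large constant depending only on $d$. Put $\Xi_*=m\beta_*$, $\sigma=e^{-20\beta_*}$ and $\sigma_1=\sigma/\mathsf t$, where $\mathsf t=\poly$ is large. Displace each particle independently by $\eps\sigma\xi$, where $\xi$ has density proportional to $(1-|\xi|^2)_+^{\mathsf t^2}$. The displaced configuration $y$ has weight $\lam^N\mathsf P^\eps(y)$, where $\mathsf P^\eps(y)$ is the probability that displacing $y$ produces a packing.

The \emph{gap} of $e=\{x,z\}$ is $g_e=(|y_x-y_z|-1)/\eps$, smoothly truncated so that it is constant for lengths below $1/2$ and above $2$. Derivatives are always taken in $y/\eps$, so $g_e$ has second derivatives $O(\eps)$. An edge is \emph{tight} if $g_e<2\sigma$. The probability $\mathsf P^\eps$ factorizes over connected clusters of tight edges. For a finite set $A$ of edges and arbitrary real gaps, let
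\[
\mathsf P_A(g)=\mathbb P(g_e+\sigma D_e\xi\ge0\text{ for all }e\in A),\qquad \Theta_A=-\log\mathsf P_A .
\]
By Pr\'ekopa's theorem $\Theta_A$ is convex. Order the edges of $B(x,R/2)$ at random, and let $\Theta_x$ be half the expected sum of the increments of $\Theta$ due to the edges at $x$. These shares add up to $\Theta_A$ over any tight cluster $A$ of diameter less than $R/2$.

Fix a smooth convex $\psi$ that vanishes on $[1/2,3]$ and has $\psi''\ge1$ on $[-1,1/4]$. We require that it equal $g+O(1)$ for $g\ge3$, equal $\log(1/g)+O(1)$ on $[\sigma_1,1/2]$, and have slope between $-2/\sigma_1$ and $-1/\sigma_1$ below $\sigma_1$. The \emph{block} at $z$ consists of the edges touching $B(z,w)$. Its weight is $\beta(z)=\sum\psi(g_e)$, and it is \emph{bad} if $\beta(z)>10\beta_*$. An \emph{animal} is a set of $m$ centers that is $3w$-separated and connected by steps of length at most $r_1=w^{3d}$. Its weight is the sum of the weights of its blocks. Define the convex function
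\[
\Xi_x=\log\sum_{\text{animals in }B(x,R)}e^{\text{weight}}+R^{-2d}\sum_{e\subset B(x,R)}\psi(g_e).
\]
There are at most $w^{Cm}$ animals in the sum, so $\Xi_x>\Xi_*$ implies that one has weight at least $\Xi_*/2$. If $\Xi_x\le5\Xi_*$, then no animal consists of bad blocks. In that case tight clusters near $x$ have diameter at most $r_1m$, and gaps near $x$ are at least $-5\Xi_*\sigma_1$.

Let $\chi$ be a smooth cutoff that drops from $1$ to $0$ on $[3\Xi_*,3\Xi_*+1]$. Let $\pi$ be smooth and convex, zero on $(-\infty,0]$, affine beyond $4\Xi_*$, with $\pi',\pi''\ge1$ on $[1,3\Xi_*]$. For a large $\mathsf M=\poly$ put $\Phi=\Phi_0+\mathsf M^{-1}\Phi_1$, where
\begin{align*}
\Phi_0&=\sum_x\big(\chi(\Xi_x)\Theta_x+\mathsf M\,\pi(\Xi_x-2\Xi_*)\big),\\
\Phi_1&=\sum_x\pi\Big(\Xi_x+R^{-3d}\sum_{e\subset B(x,3R)}\sqrt{1+g_e^2}-1.2\,\Xi_*\Big).
\end{align*}

\begin{lemma}\label{lemPhi}
The functions $\Phi_0$ and $\Phi_1$ are convex and nonnegative, with first and second derivatives at most $\poly$. We have $\partial_e\Phi_0=0$ when $g_e\in[1/2,3]$. We have $\partial_e\Phi_0\le-c/\sigma_1$ when $g_e\le-2\sigma$, and also when $g_e\le0$ and all edges adjacent to $e$ have gap at least $1/2$.
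\end{lemma}
\begin{proof}
We first bound the derivatives of $\Theta_A$ for $A\subset B(x,R/2)$ when $\Xi_x\le5\Xi_*$. Differentiating $\mathsf P_A$ in a direction $D\zeta$ amounts to differentiating the density of the noise in the direction $\zeta$. A dilation has $D\zeta\equiv1$. Dilating and then moving one end of $e$ toward the other gives $D_e\zeta=0$ and $D_{e'}\zeta\ge1$ for $e'\ne e$. All first derivatives and mixed second derivatives of $\mathsf P_A$ are nonnegative, so these directions control every derivative of order at most two. Such derivatives are therefore at most $\poly(\mathsf P_A+e^{-c\mathsf t^2})$. Dilation also shows that $\mathsf P_A\ge\exp(-\poly)$, with an exponent independent of $\mathsf t$. This gives the derivative bounds.

For convexity, group the terms $\chi(\Xi_x)\Theta_x$ by tight clusters. If all cutoffs on a cluster $A$ equal $1$, its terms add up to $\Theta_A$. Otherwise $\Xi_x\ge3\Xi_*$ at one of its vertices. The penalty at such a vertex has Hessian at least $\mathsf M\,\Xi_x''$, and $\Xi_x''\ge R^{-2d}$ on the tight edges nearby. Where $\chi'\ne0$ it also supplies $\mathsf M\,\Xi_x'\otimes\Xi_x'$. For large $\mathsf M$ these dominate all terms of the cluster. The last assertions follow from the slope of $\psi$ where the cutoff at an endpoint of $e$ is below $1$, and otherwise from the slope of $\Theta_{\{e\}}$ at $0$.
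\end{proof}

Next we add an elastic term. For a matrix $F$ let $s=|F|/\sqrt d$. For $s\le3$ put $Q(F)=1-c_1-c_2+c_1s^2+c_2s^q$, where $q$ is a large even constant, $c_1$ is small, and $2c_1+qc_2=d$. Continue $Q$ convexly so that it is quadratic for large $s$. Then $Q$ is uniformly convex, with bounded second and third derivatives. Since $\det F\le s^d$, with equality only for conformal $F$, the function $W=Q-\det$ satisfies $W\ge c\dist^2(F,\SO(d))$ for $s\le2$, and it vanishes on $\SO(d)$.

Near a rigid motion, Lemma~\ref{lemKorn} gives $\eps^{-2}\int_{\text{cell }x}W(\nabla y)=q_x(g)+O(\eps|g|^3)$ for a $\Gamma$-invariant quadratic form $q_x$ in the nearby gaps. Let $\Psi_x$ be $-q_x(g)$ times two smooth invariant cutoffs. The first equals $1$ when these gaps are at most $2\Xi_*$ in size and vanishes when one exceeds $3\Xi_*$. The second, $\omega_x(y)$, restricts $y$ on $B(x,10R)$ to a small constant distance from the proper rigid motions. The \emph{reference Hamiltonian} is
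\[
H(y)=\Phi(g)+\kappa\sum_x\Big(\eps^{-2}\int_{\text{cell }x}W(\nabla y)+\Psi_x(y)\Big).
\]
The second sum is negligible on typical configurations. Its purpose is to control all the others.

A \emph{small potential} is a sum $U=\sum_{j,x}U_{j,x}$, where $U_{j,x}$ depends on $y$ in the lattice ball $B(x,3L_j)$. It must be invariant under rigid motions and covariant under lattice symmetries, and $U_{j,x}$ and its first two derivatives must be at most $n^{-10}L_j^{-100d}$.

For $|a-1|\le m^2\eps$ and $y_x=ax+\eps v_x$, let $h_x(v)$ be the part of $H+U$ belonging to $x$, with $W$ replaced by $Q(aI+\eps\nabla v)-\eps Q'(aI)\cdot\nabla v-a^d$. We have changed only null Lagrangians, so conditional laws are unchanged. By covariance, $h_x(v)$ makes sense on any structure when $v$ is read in charts.

Write $\Br_F(x;\theta)=F(x+\theta)-F(x)-F'(x)\theta$. For $Q$ and $W$ this refers to the rescaled functions $X\mapsto\eps^{-2}Q(aI+\eps X)$ and $X\mapsto\eps^{-2}W(aI+\eps X)$.

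\begin{lemma}\label{lemW}
\begin{enumerate}
\item If $\bar F$ is deterministic, $\E F'=0$ and $\E|X|^2\le\Lam^C$, then
\[
\E\Br_Q(X;\bar F+F')\ge\Br_Q(0;\bar F)+c\,\E|F'|^2-\eps\Lam^C|\bar F|^2 .
\]
\item Let $Y$ be a field on $G\in\cG$ with $|\nabla Y|\le2\sqrt d$ on a set $\cT$ containing the holes. Write $O^T\nabla Y=aI+\eps\bar F$ for any field of rotations $O$. Then $\Br_W(0;\bar F)\ge-\eps\Lam|\bar F|^2$ on $\cT$, and
\[
\int_{\cT^c}\Br_W(0;\bar F)\ge c\eps^{-2}\int_{\cT^c}\dist^2(\nabla Y,a\SO(d))-\eps\Lam\int_{\cT^c}|\bar F|^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The left side is the mean of $\Br_Q(X;\bar F)+\Br_Q(X+\bar F;F')+(Q'(X+\bar F)-Q'(X))\cdot F'$. The rescaled $Q$ has third derivatives $O(\eps)$, so we may set $X=0$ in the first and third terms. The third then has mean zero.

(2) Where $|\nabla Y|\le2\sqrt d$ the bounds hold pointwise. Let $Z$ be the remaining set. By Lemma~\ref{lemStruct} and Lipschitz truncation~\cite[Appendix]{FJM}, $Y$ agrees with a periodic $C$-Lipschitz map outside a set of measure $C\int_Z|\nabla Y|^2$. The two maps have the same integral of the determinant. Hence $\int_Z\det\nabla Y\le C\int_Z|\nabla Y|^2$, and $Q$ dominates this when $q$ is large.
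\end{proof}

\subsection{Transport inequalities}

A \emph{mass of scale $\rho$} is a sum of squares of smooth averages of $v$ over balls of radius about $\rho\ge\Lam$, normalized to have size $\rho^{-2}|v|^2$ per site on constant fields. A random field is \emph{admissible} if it is fixed outside a finite set of free vertices and has density proportional to
\[
\exp\Big(-\sum_xh_x(v)-\cM(v)-\text{a linear function of }v\Big).
\]
Here $\cM$ is a sum of such masses and of $\sum_xt(x)|v_x|^2$. The function $t$ is a nonnegative constant plus $e^{-\mathsf d/R}\mathbf 1_{\mathsf d\le R^2}$, where $\mathsf d$ is the distance to the fixed vertices. A vertex is \emph{soft} if $t$ is below a suitable $1/\poly$ within distance $10R$ of it.

Suppose $v$ has density proportional to $e^{-\mathcal H}$, and let $v'=v+\theta(v)$ be the Brenier map onto another law. Writing $\Ent$ for differential entropy, change of variables and integration by parts give
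\begin{equation}\label{eqEnt}
\Ent(v')=\Ent(v)+\E\,\nabla\mathcal H(v)\cdot\theta-\cR,\qquad \cR=\E\tr\big(\nabla\theta-\log(I+\nabla\theta)\big)\ge0 .
\end{equation}
A singular part of $\nabla\theta$ is counted in $\cR$ with its trace; see~\cite{Cor}. The next lemma expresses the entropic stiffness of hard spheres, and shows that it absorbs the non-convex term $\Psi$. We prove it in Appendix~\ref{appendix}.

\begin{lemma}\label{lemAbsorb}
Let $v$ be admissible, let $y^0=a\,\mathrm{id}+\eps v$ in charts, and let $y$ be a random field. Put $\Delta=g(y)-g(y^0)$ and $\Br_\Phi=\Br_\Phi(g(y^0);\Delta+\alpha)$ for a deterministic $\alpha$. There are numbers $\cR_x\ge0$ with $\sum_x\cR_x\le\cR+\E\Br_\Phi$ for which the following holds. Let $x$ be soft. Suppose that on $B'=B(x,10R)$ we have $\alpha=0$ and $y_z=Y_z+\eps O_z(v_z+\theta_z)$, with $Y$ and the rotations $O_z$ deterministic. Then, with $F=(O_x^T\nabla y-\nabla y^0)/\eps$,
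\[
\E|\Br_{\Psi_x}(y^0;F)|\le\frac{\Lam}{10}\cR_x+\frac1{m|B'|}\sum_{B'}\E|\Delta|^2+\Lam^C\sum_{B'}\big(\eps\E|F|^2+|\nabla O|^2\big).
\]
\end{lemma}

\begin{lemma}\label{lemT2}
Let $v$ be admissible and use the norm $\|\theta\|_*^2=\kappa\|\nabla\theta\|^2+\cM(\theta)$. The squared Wasserstein distance from $v$ to any law is at most $C$ times the relative entropy of that law. In particular, a function that is $1$-Lipschitz for $\|\cdot\|_*$ has variance at most $C$, and tilting by an $s$-Lipschitz function produces relative entropy at most $Cs^2$.
\end{lemma}
\begin{proof}
By~\eqref{eqEnt} the relative entropy is $\cR+\E\Br_{\mathcal H}(v;\theta)$. The terms $Q$ and $\cM$ contribute at least $c\E\|\theta\|_*^2$. Up to $o(\kappa)\E\|\nabla\theta\|^2$, the terms $\Phi$ and $U$ contribute $\E\Br_\Phi\ge0$. The term $\kappa\Psi_x$ is absorbed by Lemma~\ref{lemAbsorb} when $x$ is soft, and by the mass $t$ otherwise. The variance bound follows by linearization. For a tilt, the relative entropy is at most $s$ times the Wasserstein distance.
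\end{proof}

Fix a large integer $K$. All estimates will be uniform in $K$. Let $v^\circ$ be the field without masses on the lattice torus $\mathbb T_*$ of side $\lceil L_K^{10}\rceil$, normalized to have spatial mean zero. Lemma~\ref{lemT2} applies to it by letting a constant mass tend to zero. Let $f(a)$ be its free energy per site, put $\mu=\log(\lam\eps^d)$, and define
\[
\pp=\max_{|a-1|\le m^2\eps}\frac{\mu-f(a)}{a^d|\LL|}.
\]
From now on $a$ denotes the maximizer.

\begin{lemma}\label{lemSpacing}
The maximizer is interior. The number $p=-2\eps f'(a)/|E|$ satisfies
\begin{equation}\label{eqp}
p=\eps\pp\,\frac{2d\,a^{d-1}|\LL|}{|E|}=1+o(1),\qquad -\E\,\partial_e\Phi(v^\circ)=p+O(\Lam^{-1/2}).
\end{equation}
Changing the terms of $U$ of index at least $j$ changes $a$ by at most $\eps L_j^{-10d}$.
\end{lemma}
\begin{proof}
A product trial measure gives $f(1+\eps)\le C$. Lemma~\ref{lemPhi} gives $\Phi\ge\sum_e(3(g_e)_--C)$. With the uniform convexity of $Q$ this yields $f(1+\eps s)\ge\frac32|E|s_--C\log\Lam$. Since $d\mu\eps=|E|/2+o(1)$, the maximizer has $|s|\le C\log\Lam\ll m^2$. The first formula in~\eqref{eqp} is the stationarity condition. For the second, $\nabla v^\circ$ has mean zero and variance at most $C\Lam$, so $W$, $\Psi$ and $U$ contribute at most $\kappa\poly$ to $\eps f'$.

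Finally, transport the field at one spacing to the field at another. Lemmas~\ref{lemW} and~\ref{lemAbsorb}, with $Y$ linear, give $\Br_f(a;a'-a)\ge c\kappa(a'-a)^2/\eps^2$. The change in $U$ moves $f$ by at most $L_j^{-100d}$, and the last claim follows.
\end{proof}

\subsection{Locality of the free energy}

\begin{lemma}\label{lemScreen}
Suppose two fields have the same admissible conditional laws within distance $t\rho$ of a set $D$ in a lattice region. Suppose that there all interactions have range at most $\rho$, every vertex is within $\rho$ of a mass of scale at most $\rho$, and the second moments of the fields sum to at most $\mathsf m$. Then the squared Wasserstein distance, and the squared total variation distance, between their laws on $D$ are at most $\Lam^C\rho^4\mathsf m\exp(-t/\Lam^C)$.
\end{lemma}
\begin{proof}
Use the local norm $\sum(|\nabla\theta|^2+\mathsf w|\theta|^2)$, where $\mathsf w\ge\rho^{-2}$ is the local strength of the masses. It is equivalent to $\|\theta\|_*^2$ up to $\Lam^C$. Given an optimal coupling on a neighborhood of $D$, one of its $s$ outermost collars of width $10\rho$ carries at most a fraction $1/s$ of the cost. In each copy, condition on the field outside the middle of this collar. Condition also on Gaussian observations of the field just inside, chosen to create the boundary mass required for admissibility, and use the same noise in both copies. After a shift by an extension of the difference of these data, the two conditional laws differ by a Lipschitz tilt. Cutting off $\theta$ across the collar shows that the best extension has expected squared norm at most $C$ times the cost of the collar.

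By Lemma~\ref{lemT2} we can recouple inside at $\Lam^C/s$ times the previous cost. Take $s=2\Lam^C$ and iterate. For total variation, perform the last step without the shift and use Pinsker's inequality.
\end{proof}

Fix a large constant $C_1$ and let $r_0=\Lam^{C_1+2}$. On a structure $G$, call $x$ \emph{free} if $r(x)\ge r_0$. Let $H$ contain the terms at vertices with $r(x)\ge r_0/2$. Where $\Phi$ is truncated, add a quadratic in the gaps with coefficients $\poly$ so that it stays convex; this involves no free vertex. Let $\rho(x)$ be $r(x)/(\Lam^{C_1}\log r(x))$, rounded to a power of two. In the next statement, $h_x$ keeps only the terms of $U$ with range at most $\rho(x)$, and $\cM$ consists of a mass of scale $\rho(x)$ at each free $x$ together with the boundary mass.

\begin{prop}\label{propCan}
On every $G\in\cG$ with $\mathsf L\le2L_K$ there is an admissible field $v$ of mean zero, vanishing off the free vertices, such that:
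\begin{enumerate}
\item $|\Ent(v)-\E\sum_xh_x(v)+Nf(a)|\le\Lam^C\cW$ and $\E\cM(v)\le\Lam^C\cW$;
\item $\E|\nabla v_x|^2$ and $\E|v_x|^2$ are at most $C\Lam$, and the average of $v$ over $B(x,\rho(x))$ has second moment at most $C\Lam\rho(x)^{2-d}$;
\item on each ball of a bounded-overlap cover by balls $B(x,r(x)/100)$, we can couple $v$ with $v^\circ$ so that the sum over all balls of $\E(\|\nabla(v-v^\circ)\|^2+\|(v-v^\circ)/\rho\|^2)$ is at most $\Lam^C\cW$.
\end{enumerate}
\end{prop}
\begin{proof}
Start with no linear term. Integrate by parts against $\phi v$, where $\phi=(1+\dist(\cdot,x)/\Lam^C\rho(x))^{-2d}$. The term $Q$ is uniformly convex and the other parts of $h$ have bounded gradients, so $\E|v_x|^2\le\Lam^C\rho(x)^{d+2}$. This supplies the moments needed in Lemma~\ref{lemScreen}.

Given a lattice ball of $G$, copy to $\mathbb T_*$ its masses and its omissions from $U$. Since $d\ge3$, averages of $v^\circ$ at scale $\rho$ have variance at most $C\Lam\rho^{2-d}$. By Jensen's inequality, the modified law has relative entropy (modulo constants) and expected mass at most $\Lam^C\sum\rho(x)^{-d}$, summed over the ball. By Lemma~\ref{lemT2} it can be coupled with $v^\circ$ at this cost. By Lemma~\ref{lemScreen} it agrees with $v$ in the middle of the ball up to an error $r^{-10d}$. Near the fixed vertices we use the moment bound instead. Since $\sum_x\rho(x)^{-d}\le\Lam^C\cW$, this gives (3).

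For the free energy, replace $\rho(x)$ by $\min(\rho(x),2^i)$, both in the masses and in the choice of terms of $U$. Interpolate linearly from $i$ to $i+1$. The derivative of the free energy is a sum of local expectations over the vertices with $\rho(x)>2^i$. Compare each with its value on $\mathbb T_*$ at constant scale. If $\rho(x)\ge2^{i+3}$, the difference is at most $r(x)^{-3d}$ by Lemma~\ref{lemScreen}. The remaining vertices contribute $\Lam^C2^{-id}$ each on average, by the preceding paragraph. At the smallest scale, continue by adding a large constant mass and then switching off everything else. The same comparison applies, and the end point is a product measure. At the largest scale, the free energy per site on $\mathbb T_*$ is within $\Lam^C2^{-id}$ of $f(a)$. Summing over $i$, the logarithm of the partition function is within $\Lam^C\cW$ of $-Nf(a)$.

Now add the linear term that makes the mean zero. This law minimizes relative entropy among centered laws. By (3), subtracting the mean costs at most $\Lam^C\cW$. So the free energy bound persists, and (3) persists by Lemma~\ref{lemT2}. The remaining bounds are variance bounds from the same lemma.
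\end{proof}

\section{Marks and the recursion}\label{secRec}

\subsection{The initial expansion}

A cell is \emph{wild} if $\dist(\nabla y,\SO(d))>\Lam^{2/3}\eps$ somewhere on it. A vertex is \emph{atypical} if its cell is wild, if $\Xi_x>\Xi_*$, or if it is within $10r_0$ of a hole. Group the atypical vertices into components, joining those within $1000R$ of each other and those near a common hole.

At distance more than $20R$ from the atypical vertices, the field is locally a configuration with structure $G$, by Lemma~\ref{lemKorn}. There $\Phi$ reduces to $\sum\Theta_x$, and $\Psi$ cancels $W$ up to $\eps\poly$. The factor of $\mathsf P^\eps$ for a cluster $A$ lies between $\mathsf P_A(g-\eps^{2/3})$ and $\mathsf P_A(g+\eps^{2/3})$. So the true weight is $\lam^Ne^{-H}$ times a factor $1+O(\eps^{1/2})$ for each such vertex, times one factor for each component. The latter is the ratio of the true and reference weights near the component, and it vanishes unless $y$ is locally a configuration with structure $G$.

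Write each factor as $1+(\text{factor}-1)$ and expand, leaving the components that contain holes unexpanded. By Lemma~\ref{lemStruct}(1), the hard sphere partition function on the torus is
\begin{equation}\label{eqZ}
Z=\sum_{G\in\cG}\sum_S\int\lam^N\mathcal K(S,y)\,e^{-H(y)}\,dy .
\end{equation}
The set $S$ of \emph{marks} consists of the holes with their components, the other selected components, and the selected single vertices. The signed weight $\mathcal K$ is local and invariant under rigid motions.

\subsection{Removing islands}

We now transform~\eqref{eqZ} successively at levels $k=0,1,\dots,K-1$. Before level $k$ the weight $\mathbf w$ of a term is a product of factors attached to marks and factors of range at most $200L_{k-1}\ll\ell_k$. Away from the marks it is the weight of $H+U$, where $U$ contains terms of index $j<k$. Let $a_k$ and $\pp_k$ be the spacing and pressure for this $U$. Write $\ell=\ell_k$ and $L=L_k$.

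A \emph{$k$-island} is the nonempty set of marks in a piece cut off by an unmarked lattice annulus with radii $\ell,3L$, provided that every hole-free path from it to another mark is longer than $100L$. Each island chooses the center of such an annulus uniformly at random, and we take that center as the origin. The piece with its marks and its center is a \emph{pattern} $P$. Shapes of holes are not part of the pattern, so there are finitely many patterns.

Let $\rho$ be an integer close to $L/(\Lam^{C_1}\log L)$. Let $J$ be the set of points of $\rho\LL$ at distance more than $\rho$ from the complement of $\{L/4<|x|<L\}$. For $z\in J$, let $(\Pi y)_z$ be $\rho^{d/2-1}/\eps$ times a smooth radial average of $y$ over $B(z,\rho/3)$. Let $\gamma$ be the standard Gaussian density on $(\R^d)^J$. Call $o\in(\R^d)^J$ \emph{good} if, for some map $\iota(x)=a_kOx+b$ with $O\in\SO(d)$, the nearest-neighbor Dirichlet energy of $o-\Pi\iota$ on $J$ is at most $T_k$. Let $\iota_o$ be the best such map, with $b$ chosen to match the means.

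Let $\zeta_o(y)$ be a smooth cutoff in $\eps^{-2}\sum|y_x-\iota_o(x)|^2$, summed over $L/8<|x|<2L$. It equals $1$ below $L^{2d}$ and $0$ above $2L^{2d}$. We call data in its support \emph{tame}. Define
\[
\chi(y)=\int_{\text{good}}\gamma(o-\Pi y)\,\zeta_o(y)\,do\in[0,1)
\]
and
\begin{equation}\label{eqz}
z_P(y)=\int_{\text{good}}\gamma(o-\Pi y)\,
\frac{\int\mathbf w_P(y')\,\zeta_o(y')\,\gamma(o-\Pi y')\,dy'}{\int\mathbf w_\emptyset(y')\,\gamma(o-\Pi y')\,dy'}\,do .
\end{equation}
The inner integrals are over the fields inside radius $L$, with $y'=y$ outside. The weight $\mathbf w_P$ has the pattern $P$ inside and includes the probability of its center. The weight $\mathbf w_\emptyset$ has the unmarked lattice ball inside. By Fubini's theorem,
\[
\int\mathbf w_P\,\chi=\int\mathbf w_\emptyset\,z_P
\]
for every value of the outside field.

Insert $1=(1-\chi)+\chi$ at every $k$-island. Keep the islands that receive $1-\chi$, and remove the others by this identity. By Lemma~\ref{lemStruct}(2), each resulting term carries a sum of $\prod z_P$ over sets of placed patterns. Each pattern must be \emph{allowed}, meaning that it becomes an island when inserted alone. No two may \emph{conflict}, meaning that they fail to be two islands when inserted together. There are no further conditions: removing an island does not affect whether any other cluster is an island at any level up to $k$.

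Expand $\prod(1-\mathbf 1_{\text{conflict}})$ over pairs. The sum becomes
\[
\prod_{P\text{ allowed}}(1+z_P)\ \sum_{\mathcal P}c(\mathcal P)\prod_{P\in\mathcal P}\frac{z_P}{1+z_P}.
\]
Here $c(\mathcal P)$ is the signed count of graphs of conflicts on $\mathcal P$ with no isolated vertex. It factorizes over components, and $|c(\mathcal P)|\le2^{|\mathcal P|}$ by inclusion--exclusion. The members of $\mathcal P$ become new marks, \emph{born at level $k$} and located at their centers. Each has another within distance $200L$. The first product defines $U_{k,x}=-\sum_P\log(1+z_P)$, summed over the patterns centered at $x$. All of these patterns are allowed unless there is a mark within $200L$ of $x$. This completes the step, and $Z$ is unchanged.

\begin{prop}\label{propInd}
For each $k<K$, the sum of $|z_P|$ over the level-$k$ patterns with a given center is at most $e^{-\tau_k}$. The same holds for first and second derivatives. In particular, $U$ remains a small potential.
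\end{prop}

We prove this by induction. Until the end of Section~\ref{secInd} we assume it for all levels below $k$, and write $a=a_k$ and $\pp=\pp_k$.

\section{A Peierls bound}\label{secPeierls}

The \emph{record} of a term before level $k$ consists of the following data.
\begin{itemize}
\item The structure $G$.
\item A maximal $100R$-separated \emph{net} in the marked components, and the marked single vertices. Let $b_*$ be the total number of these points.
\item The locations of the $b_j$ marks born at each level $j<k$.
\item For each $j\le k$, a minimal cover of the marks present before level $j$ by $N_j$ balls of radius $\ell_j/100$.
\item For each $j<k$, the $I_j$ balls of this cover that are farther than $1000L_j$ from the others, and the centers of the corresponding islands.
\end{itemize}
By Lemma~\ref{lemStruct}(3), each of these $I_j$ balls contains a $j$-island, so it carries a factor $1-\chi$. The annuli on which these factors depend are disjoint and unmarked. We write their product as $e^{-\mathcal I}$. Define
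\[
\cost=100\tau_0b_*+cn\Vh+\sum_{j<k}\tau_j(b_j+\Lam I_j).
\]

\begin{prop}\label{propPeierls}
\begin{enumerate}
\item[(a)] If $L_k/2\le\mathsf L\le2L_K$, the terms with a given record have total absolute weight at most $\exp(\pp V+\Lam^C\cW(G)-0.99\cost)$.
\item[(b)] Let $v$ be admissible on a perfect lattice torus of spacing $a$, with no masses or linear terms on $B(0,10\ell_k)$. Suppose that $|\E\nabla v|\le1$ and $-\E\,\partial_e\Phi\in[0.6,1.9]$ everywhere, and that $\E\nabla v$ has $\ell^2$ norm at most $1$ on $B(0,10\ell_k)$. For a record without holes and with marks in $B(0,\ell_k)$, the expectation under $v$ of the total absolute weight, relative to the unmarked weight, is at most $\exp(-0.99\cost)$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove the two parts together. Bound the factors of single vertices by $C\eps^{1/2}$, and those of marks born at level $j$, summed over patterns, by $Ce^{-\tau_j}$. Restoring the terms of $U$ that are missing near marks costs $O(1)$ per recorded mark. In (a) we also drop the terms of range above $\rho(x)$, at a cost $O(\cW)$.

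\medskip\noindent\emph{Step 1: releasing edges.}
Bound the factor of each marked component by the sum of its \emph{true} and \emph{reference} weights. Components with holes are always true. Fix one choice for each component, and let $\cT$ consist of the holes and the $200R$-neighborhood of the true net points. On $\cT$ the field is locally within $Cn\eps$ of a rigid motion.

We \emph{release} certain edges. First release all edges outside the holes and within $10r_0$ of them. Next, while some animal within $20R$ of a true component has weight at least $\Xi_*/2$ on its unreleased edges, release all edges within distance $2$ of its blocks. Finally, at each reference net point, note a wild cell within $20R$ if there is one. If there is none, release an animal of weight at least $\Xi_*/2$ in the same way. Suppose this uses $q$ animals and $q'$ wild cells. By Lemma~\ref{lemKorn}, a wild cell in $\cT$ forces a large gap, so the net has at most $q+q'+\Lam^C\Vh$ points.

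Put $\alpha_e=1-\lfloor g_e\rfloor$ on released edges and $\alpha_e=0$ elsewhere. Let $H_\alpha$ be $H+U$ with $\Phi(g)$ replaced by $\Phi(g+\alpha)$, and with the terms $W$ and $\Psi$ deleted on $\cT$. The shifted gaps have $\Xi_x\le\Xi_*$ on $\cT$. Dropping the constraints of released edges increases the true weight, and by Lemma~\ref{lemPhi} the shift decreases $\Phi_0$. The change in $\mathsf M^{-1}\Phi_1$ is at most $\frac1{100}\sum|\alpha_e|$. So $e^{-H_\alpha}$ essentially bounds the weight, and we now extract a gain.

The animals release at most $Cmw^dq$ edges, and the edges counted in their weights have $\sum\psi(g_e)\ge q\Xi_*/2$. Edges with $g_e>1/2$ contribute at most $\sum((\alpha_e)_-+C)$ to this sum. Among the others, choose a set $A$ of edges at mutual distance at least $3$ that carries a fraction $c$ of their contribution. Shift the edges of $A$ last. Lemma~\ref{lemPhi}, or the tail of the noise in the true case, gives a factor $\exp(-c(g_e)_-/\sigma_1)$ for $e\in A$, and $\exp(-c(g_e+2\sigma)_-/\sigma_1)$ for other released edges.

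Fix the integers $\alpha_e$ and integrate over one endpoint of each $e\in A$. This vertex ranges over a set of diameter $C\eps$, and
\[
\int_{-\infty}^{1/2}\exp\big(c'\psi(g)-cg_-/\sigma_1\big)\,dg\le C
\]
for small $c'$. Moving the vertex by $O(\eps)$, with its shifted gaps kept in $[1/2,3]$, changes $H_\alpha$ by $O(1)$ and does not change $\mathcal I$. Indeed $\Phi_0$ does not change, and the force from $W$ is at most $C\kappa\Lam^{2/3}$. We may therefore replace the integral by $C$ times one in which the vertex is free to move by a further $\eps/4$. Since $C_0$ is large, our choices contribute at most
\begin{equation}\label{eqRelease}
\exp\Big(-cq\Xi_*+\Lam^C\Vh+\sum_e\big(\tfrac14(\alpha_e)_--3(\alpha_e)_+\big)\Big)\int_\Omega\lam^Ne^{-H_\alpha-\mathcal I}\,dy .
\end{equation}
On the enlarged event $\Omega$, released edges have $g_e+\alpha_e\in[1/2,3]$ and other edges of $\cT$ outside the holes have $|g_e|\le2\Xi_*$. The noted cells still have strain at least $\Lam^{2/3}\eps/2$, and the field is still a configuration on the vertices that are not free.

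\medskip\noindent\emph{Step 2: the coupling.}
In (a), fix the positions of the vertices that are not free. Cover the free vertices by balls $B(x,\rho(x))$ with bounded overlap, and fix the average of $y$ over each ball to precision $\eps\rho^{-d}$. In both parts, let $y$ have the law proportional to the remaining integrand, which in (b) includes the masses and linear terms. In the variables $y/\eps$, the logarithm of the integral is the entropy of this law minus its mean energy.

In (a), let $v$ be the field of Proposition~\ref{propCan}, and put $Y=\E y$ and $u=(y-Y)/\eps$. Let $\mathsf A(x)^2$ be the mean of $\eps^{-2}\dist^2(\nabla Y,a\SO(d))$ over $B(x,10\rho(x))$. Patch the rotations from~\eqref{eqFJM} by a partition of unity and project to $\SO(d)$ where possible. This gives bounded matrices $\tilde O_x$ with $|\nabla\tilde O|\le C\min(1,\eps\mathsf A)/\rho$. They are rotations except at \emph{exceptional} vertices, where $\eps\mathsf A\ge c$. Put $O_x=\tilde O_x$, or any rotation if $x$ is exceptional. Let $v'_x=\tilde O_x^Tu_x$, plus an independent standard Gaussian at free exceptional vertices, and couple $v'=v+\theta$ by the Brenier map.

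In (b), write $y=a\,\mathrm{id}+\eps v'$ and couple $v'=v+\theta$ by the Brenier map. Put $Y=a\,\mathrm{id}+\eps\E\theta$, $u=(y-Y)/\eps$ and $O_x=I$.

In the frame $O_x$, the increment from $v$ to $y$ near $x$ is $\bar F+F'$, where
\[
\bar F=(O_x^T\nabla Y-aI)/\eps,\qquad F'=O_x^T\nabla u-\nabla v,\qquad \E F'=0 .
\]
Set
\[
\cV=\E\|F'\|^2,\qquad \cD=\eps^{-2}\int_{\cT^c}\dist^2(\nabla Y,a\SO(d)),
\]
and let $\Dall$ be the same integral over all of $\MM$. By~\eqref{eqFJM}, $\|\bar F\|^2+\|\mathsf A\|^2\le C\Dall$. The strain bound on $\cT$ gives $\Dall\le\cD+C\cV+\Lam^Cn^2(b_*+\Vh)$. We call a quantity an \emph{error} if it is at most
\[
o(\kappa)(\cD+\cV)+C\Lam^{-1/3}\Big(b_*+\sum_{e\text{ released}}(1+|\alpha_e|)\Big)+\Lam^C\cW ,
\]
where the last term is permitted only in (a). In particular $n^{-4}(\Dall+\cV)$ is an error.

There are at most $C\eps^2\Dall$ exceptional vertices, so a loss of $\Lam^C/\eps$ at each is an error. Predict $u$ at each of them from a neighbor, along a spanning forest. This shows that $\Ent(u)$ exceeds $\Ent(v')$ by at most an error.

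\medskip\noindent\emph{Step 3: second-order terms.}
Since the determinant is a null Lagrangian, $\int\det\nabla y=\int\det\nabla Y$. We claim that, up to errors,
\begin{equation}\label{eqSecond}
\E H_\alpha(y)-\E\sum_xh_x(v)+\cR\ge\mathcal L'+\bar{\mathcal L}+\sum_e\alpha_e\,\E\,\partial_e\Phi(v)+c\kappa(\cD+\cV),
\end{equation}
where
\[
\mathcal L'=\sum_x\E\,h_x'(v)\cdot F',\qquad \bar{\mathcal L}=\sum_x\E\,h_x'(v)\cdot\bar F+\frac\kappa\eps\int W'(aI)\cdot\bar F .
\]
Expand each term about $v$. The remainder of $U$ is an error. The remainder of $\Phi$ is $\E\Br_\Phi\ge0$ plus an error from the curvature of $g$. By Lemma~\ref{lemW}, the remainders of $Q$ and of the determinant give $c\kappa(\cD+\cV)+\kappa\int_\cT\Br_W(0;\bar F)$.

The last integral pays for the deletion of $W$ on $\cT$. If $\E|\nabla u|^2\le n^3$ on a cell of $\cT$, then Lemma~\ref{lemKorn} and the definition of $\Omega$ place the rescaled strains of both $y$ and $Y$ within $\poly$ of one deterministic matrix, of size $C\sum|\alpha_e|$ over nearby edges. The loss is then $\kappa\poly(1+\sum|\alpha_e|)$. If $\E|\nabla u|^2>n^3$, the deleted term is at most $C\kappa n^2=o(\kappa)\E|F'|^2$.

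For $\Psi$, use Lemma~\ref{lemAbsorb} at distance more than $10R$ from $\cT$, the released edges and the exceptional vertices. There
\[
|\Delta|^2\le C\big(\eps^{-2}\dist^2(\nabla Y,a\SO(d))+|F'|^2+\eps^2|\bar F|^2|\nabla v|^2\big),
\]
so we lose $(\cR+\E\Br_\Phi)/10$ and an error. Elsewhere $|\Br_\Psi|\le\poly(1+|\Delta|+\eps|F|^2)$, which after multiplication by $\kappa$ is an error. This proves~\eqref{eqSecond}.

\medskip\noindent\emph{Step 4: first-order terms.}
In (b) we have $\bar F+F'=\nabla\theta$. So $\mathcal L'+\bar{\mathcal L}$ cancels the corresponding term in~\eqref{eqEnt}, and the masses only help, by convexity. What remains is $-\sum_ep_e\alpha_e$ with $p_e\in[0.6,1.9]$.

For (a), consider $u-O_xv$ on a covering ball with center $x$. Its gradient is controlled by $F'$ and $\eps\mathsf A\nabla v$, and its average has second moment at most $\Lam^C\rho^{2-d}$. The Poincar\'e inequality gives
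\begin{equation}\label{eqHardy}
\E\|\theta/\rho\|^2\le\Lam^C(\cV+\cW+\eps^2\Dall).
\end{equation}
Hence $\E\,\nabla\cM(v)\cdot\theta$ is an error, by Cauchy--Schwarz. The linear term in the law of $v$ contributes nothing, because $\E\theta=0$. Away from exceptional vertices, the displacement at $z$ corresponding to $F'$ in the frame $O_x$ is
\[
\theta_z-\theta_x+(O_x^TO_z-I)(v_z+\theta_z).
\]
The first two terms match~\eqref{eqEnt}. The term $(O_x^TO_z-I)\theta_z$ is an error by~\eqref{eqHardy}. In the remaining term, Proposition~\ref{propCan}(3) lets us replace $\E[\partial_zh_x\otimes v_z]$ by its value for $v^\circ$, up to an error. That value is an even function of $z-x$, since $-I\in\Gamma$. Pairing $(x,z)$ with $(z,x)$ leaves
\[
O_x^TO_z+O_z^TO_x-2I=-(O_x-O_z)^T(O_x-O_z),
\]
which again gives an error. Near exceptional vertices, Cauchy--Schwarz and~\eqref{eqHardy} suffice. So $\mathcal L'$ cancels the linear term in~\eqref{eqEnt}.

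In the other linear terms of~\eqref{eqSecond}, replace $v$ by $v^\circ$. By Proposition~\ref{propCan}(3), the change in the coefficients has squared $\ell^2$ norm at most $\Lam^C\cW$. For $Q$ it carries a further factor $\eps$, since both fields have mean zero, and for $U$ it carries a factor $n^{-10}$. For $\Phi$ it multiplies $D_e\bar F+\alpha_e$, up to terms with a factor $\eps$. This quantity is controlled by $\cD$ on unreleased edges outside $\cT$, and by $\cD$ and $\Lam$ on the remaining edges. The term $\kappa\Psi$ is treated in the same way, with an extra loss $\kappa\poly\sum|\alpha_e|$. So the replacement is an error.

The mean forces of $v^\circ$ have no net force, and by $\Gamma$-invariance no torque. They are therefore combinations of the $D_e$. Also $D_e\bar F=(|\nabla_eY|-a)/\eps+O(\eps|\bar F|^2)$. After summing over $x$, every edge has the same coefficient, and testing on a dilation identifies it as $-p$. Near the holes the sum is incomplete, but there $D_e\bar F+\alpha_e$ is bounded by $\poly$, up to the same small terms. So, up to errors, these linear terms equal
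\[
-\frac p\eps\sum_e(|\nabla_eY|-a)-p\sum_e\alpha_e .
\]
Proposition~\ref{propCan}(1) and the factor $\lam^N$ contribute $N(\mu-f(a))=\pp a^d|\LL|N$. By Lemma~\ref{lemVolume} and~\eqref{eqp},
\[
\pp a^d|\LL|N+\frac p\eps\sum_e(|\nabla_eY|-a)\le\pp V-cn\Vh+C\eps\Dall .
\]
The logarithm of the conditioned integral is therefore, up to errors, at most
\begin{equation}\label{eqMaster}
\pp V-cn\Vh+\sum_ep_e\alpha_e-c\kappa(\cD+\cV)-\E\mathcal I ,
\end{equation}
with $p_e=p$. In (b) the same bound holds for the normalized integral, without the first two terms.

\medskip\noindent\emph{Step 5: collecting the cost.}
Since $\E|\nabla v|^2\le C\Lam$, each noted wild cell contributes $c\Lam^{4/3}$ to $\cD+\cV$. It therefore gains $c\Lam^{1/3}$ in~\eqref{eqMaster}.

Consider the annulus of a recorded $j$-island, and suppose that $\cD+\cV+\eps\|\bar F\|^2$, restricted to it, is at most $T_j/\Lam^C$. The differences of $\Pi y$ are averages of $\nabla y/\eps$ against kernels of bounded $\ell^2$ norm and bounded overlap. By~\eqref{eqFJM} and Lemma~\ref{lemT2}, their squared deviations from a rigid motion have expected sum at most $T_j/100+C\Lam|J|\le T_j/50$. The difference between $a_j$ and $a$ is harmless by Lemma~\ref{lemSpacing}, and tameness follows from the Poincar\'e inequality. So with probability at least $1/2$, Gaussian tails give $1-\chi\le e^{-cT_j}$. Whether or not the supposition holds, the island gains at least $T_j/\Lam^C\ge\Lam\tau_j$, up to errors.

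In (a) we must still sum over the data fixed in Step 2. Averages over neighboring balls differ by at most $C\rho$, unless the excess is paid for quadratically by $\cD$. Each ball thus contributes a factor $(\rho/\eps)^C$, and the fixed vertices and the shapes of holes contribute $\eps^{-\Lam^C\Vh}$. The product is at most $\exp(\Lam^C\cW)$.

Finally combine~\eqref{eqRelease} with~\eqref{eqMaster}. The sum over each $\alpha_e$ converges to a constant. Each animal has at most $w^{Cm}$ choices, and $A$ has at most $2^{Cmw^dq}$. So each animal gains $c\Xi_*=cC_0mw^d$. This exceeds $200\tau_0=O(m\log w)$ when $w$ is large. Net points near holes are paid for by $cn\Vh$.
\end{proof}

\section{Convergence of the recursion}\label{secConv}

\subsection{Summing over records}

Covering balls that are not isolated merge at the next level, and marks are born in groups of at least two. Hence
\[
N_0\le b_*+C\Vh,\qquad N_{j+1}\le\tfrac12N_j+I_j+\tfrac12b_j .
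\]
Since $\tau_{j+1}\le1.1\tau_j$, it follows that
\begin{equation}\label{eqCost}
\tau_kN_k\le0.55\cost,\qquad \sum_{j\le k}\tau_jN_j\le2\cost .
\end{equation}
In particular, a nonempty record has cost at least $1.8\tau_k$.

Suppose that $\mathsf L\le CL_k$ and that $G$ is given. Choosing the covers from the top down and then the marks takes at most $C\sum_j(N_j+b_j)\log L_j+Cb_*\log L_0$ bits. This is at most $\cost/100$ when $A_4$ is large.

Next, with $\cW_0=C(\log\mathsf L)^{10d+1}$,
\[
\cW(G)\le\cW_0+C\sum_{j\le k}(\log L_j)^{10d+1}\min(N_j,C\Vh)+\Lam\Vh .
\]
Use $N_j$ and~\eqref{eqCost} for $j\ge\Lam^C$, and $\Vh$ for smaller $j$. When $A_0$ and $A_3$ are large, this gives
\begin{equation}\label{eqW}
\Lam^C\cW(G)\le\Lam^C\cW_0+\cost/100 .
\end{equation}
This bound also pays for the number of structures. If there is a hole, then $N_j\ge1$ for all $j$, so $\cost\ge c\max(n,k\tau_k)$. Using $k\tau_k$ for $k\ge\Lam^{A_1+C}$ and $n$ otherwise, we get
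\begin{equation}\label{eqT}
\Lam^C(T_k+\cW_0)\le\cost/100\qquad\text{if there is a hole.}
\end{equation}

\subsection{The inductive step}\label{secInd}

\begin{proof}[Proof of Proposition~\ref{propInd}]
Fix a good $o$ and apply a rigid motion so that $\iota_o=a\,\mathrm{id}$. On the lattice torus of side $\lceil2000L\rceil$, let $v$ have the unmarked weight multiplied by $\gamma(o-\Pi y)$. This field is admissible. Let $Z_o$ be its total weight.

Since $o$ is good, there is a deterministic displacement of Dirichlet energy at most $CT_k$ that produces the averages $o$. Add it to the field of Proposition~\ref{propCan} and use the result as a trial measure. This gives
\begin{equation}\label{eqZo}
\log Z_o\ge\pp V-\Lam^CT_k .
\end{equation}
Proposition~\ref{propPeierls}(a) gives the matching upper bound, so the trial measure has relative entropy at most $\Lam^CT_k$. By Lemma~\ref{lemT2}, $v$ is tame with probability at least $1/2$. Moreover, let $\mathsf a(x)$ list the differences between the means of $\nabla v$ and $\partial_e\Phi$ at $x$ and their values for $v^\circ$. Then $\|\mathsf a\|^2\le\Lam^CT_k$.

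Now compare $v$ with its translate by a minimal vector. The two Hamiltonians differ only in that $\Pi$ is replaced by its translate $\Pi'$, and $|(\Pi'-\Pi)(\eps\theta)|\le C\|\nabla\theta\|/\rho$. By Cauchy--Schwarz, the sum of the two relative entropies is at most $\Lam^C\sqrt{T_k}/\rho$ times the Wasserstein distance. Lemma~\ref{lemT2} then gives $\|\nabla\mathsf a\|\le\Lam^C\sqrt{T_k}/\rho$. By the Sobolev inequality,
\[
\|\mathsf a\|_{2d/(d-2)}\le\Lam^C\sqrt{T_k}/\rho\ll1/\ell_k ,
\]
since $A_2$ is large. With~\eqref{eqp} and H\"older's inequality, this verifies the hypotheses of Proposition~\ref{propPeierls}(b).

Next we remove the dependence on the outside field. Let $Z(y_{\mathrm{in}},y_{\mathrm{out}})$ be the partition function of the annulus $L/4\le|x|\le L$, with the factor $\gamma$ and with the given data on its two sides. For data bounded by a fixed power of $L$, Lemma~\ref{lemScreen} shows that the law of a separating shell at radius $L/2$ varies by $o(1)$ in total variation. The density of this law is a function of $y_{\mathrm{in}}$ and the shell, times a function of $y_{\mathrm{out}}$ and the shell, divided by $Z$. It follows that
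\[
Z(y_{\mathrm{in}},y_{\mathrm{out}})\,Z(y'_{\mathrm{in}},y'_{\mathrm{out}})\le2\,Z(y_{\mathrm{in}},y'_{\mathrm{out}})\,Z(y'_{\mathrm{in}},y_{\mathrm{out}}).
\]
So on tame data, the conditional density of $y_{\mathrm{in}}$ given $y_{\mathrm{out}}$ is at most $C$ times its density on the torus. The quotient in~\eqref{eqz} is therefore at most $C/Z_o$ times the absolute weight of the torus with $P$ inserted and with the factor $\gamma$.

For patterns without holes, use Proposition~\ref{propPeierls}(b). For patterns with holes, use part (a) together with $\gamma\le1$, \eqref{eqZo}, \eqref{eqW} and~\eqref{eqT}. Summing over records gives $\sum_P|z_P|\le e^{-1.5\tau_k}$.

It remains to differentiate~\eqref{eqz}. Derivatives fall on $\gamma$, on $\zeta_o$, or on the terms $h_x$ near radius $L$, since the null Lagrangians cancel in the quotient. In the numerator they cost at most $L^C$ because of the cutoff. In the denominator they cost at most $L^C$ by the moment bounds for tame data. Since $L^C\le e^{\tau_k/2}$, the proof is complete.
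\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
We may assume $\eta<1/4$. Let $a=a_K$ and $\mathsf L=a\lceil L_K\rceil$, and let $N_\LL$ be the number of points of $a\LL$ per period. Let $\mathcal O$ be the number of displaced particles within $\eta/2$ of $a\LL$. Let $Z(s)$ be the partition function with the extra factor $\exp(s\mathcal O/N_\LL)$. Take $s=\sqrt{\tau_K}$, so that $\Lam^C\cW_0\ll s\ll\tau_K$ as $K\to\infty$.

Run the recursion with this factor, keeping the same functions $\chi$. The ball resampled at level $k$ contains at most $CL_k^d$ vertices, and $sL_k^d/N_\LL=o(1)$ for all $k<K$. All our bounds on $z_P$ were bounds on absolute weights, with room for a constant factor per mark. By induction, the extra factor therefore changes the $z_P$ with a given center by at most $CsL_k^de^{-\tau_k}/N_\LL$ in total. It changes $U$ by at most $\eta s/4$ on the whole torus.

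Apply Proposition~\ref{propPeierls}(a) with $k=K$ and sum over records. We obtain
\[
Z(0)\le\exp(\pp V+\Lam^C\cW_0).
\]
Likewise, the marked terms of $Z(s)$ have absolute weight at most $\exp(\pp V+\Lam^C\cW_0+Cs-\tau_K)$. The unmarked terms are positive, and we keep only the one whose structure is the lattice $a\LL$. Use the field of Proposition~\ref{propCan} as a trial measure. Its displacements have mean square at most $C\Lam\eps^2$, so $\E\mathcal O\ge(1-\eta/4)N_\LL$ under it. Hence
\[
\log Z(s)-\log Z(0)\ge(1-\eta/2)s-\Lam^C\cW_0 .
\]
Since $\log Z(s)$ is convex, the tilted hard sphere measure has $\E\mathcal O\ge(1-\eta)N_\LL$ for large $K$.

This measure is invariant under $a\LL$, and each site has at most one particle within distance $\eta$. Undoing the displacements, each site has such a particle with probability at least $1-\eta$. The tilt multiplies the activity by a function between $1$ and $e^{s/N_\LL}$, which tends to $1$. The correlation functions are uniformly bounded, so a subsequence converges locally as $K\to\infty$, and we may assume that $a_K$ converges too. The limit is a Gibbs measure at activity $\lam$ with the stated properties.
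\end{proof}

\appendix
\section{Entropic stiffness}\label{appendix}

Here we prove Lemma~\ref{lemAbsorb}. The proof uses only that $\Lam\ge w^m$, and it produces a coefficient $w^{Cm}$ in front of $\cR_x$. This fixes $\Lam$.

Fix a soft vertex $x$ and let $B=B(x,R/2)$. Write $g=g(y^0)$, and let $|\Delta|_0$ be the norm of $\Delta$ on the edges appearing in $q_x$. Up to $\poly\eps|F|^2$, the remainder $\Br_{\Psi_x}$ is $\omega_x(y^0)$ times the remainder of a smooth compactly supported function of these gaps. Choose a large $n_1=\poly$. If $|\Delta|\ge n_1$ somewhere on $B'$, or if one of these gaps exceeds $2n_1$ in size, the second term of the lemma covers the remainder. Otherwise the remainder is at most $\poly\min(|\Delta|_0^2,1)$, and this is what we must bound.

Call $g$ \emph{active} if $\Xi_z\ge1.5\,\Xi_*$ for some $z\in B(x,2R)$, and \emph{quiet} if $\Xi_z\le1.9\,\Xi_*$ for all such $z$. For a small $s=1/\poly$, put
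\[
\mathcal S_e(\Delta)=s^{-1}\big(\partial_e\Phi_0(g+s\Delta)-\partial_e\Phi_0(g)\big).
\]
The remainder of a convex function decreases when the increment is multiplied by $s$. For a convex function with Lipschitz gradient, it dominates the squared change of the gradient. Hence $\poly\Br_\Phi$ dominates $\sum_e\mathcal S_e(\Delta+\alpha)^2$. Through $\Phi_1$ it also dominates the sum of $|\Delta|_0^2$ over the vertices $x$ that are active, have nearby gaps at most $\poly$, and have $|\Delta|\le n_1$ on $B'$.

The trace of a convex function of a symmetric matrix decreases when off-diagonal blocks are deleted. So $\poly\cR$ dominates the sum over $x$ of $\E\min(|\nabla\theta|_{B'}^2,|\nabla\theta|_{B'})$, where $|\nabla\theta|_{B'}$ is the norm of the diagonal block indexed by $B'$. We let $\cR_x$ be the sum of the expectations of these three local quantities, divided by a suitable $\poly$.

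Condition on $v$ outside $B$. If every inside configuration with $\omega_x\ne0$ is active, we are done. Otherwise Lemma~\ref{lemKorn} gives a rigid motion such that all inactive configurations with $\omega_x\ne0$ have rescaled displacement $|u|\le\poly$ from it. Restrict the conditional law to a much larger cube $|u|\le\poly$. There its density is within a constant factor of a log-concave density proportional to $\exp(-\Phi_0(Du)+\sum_z\mathsf l_z\cdot u_z)$. The forces $\mathsf l_z$ are arbitrary. Probabilities below refer to this law.

\begin{claim}\label{claimStiff}
If the probability of being active is at most $w^{-Cm}$, then every deterministic $\phi$ with $|D\phi|\le2n_1$ satisfies
\[
|D\phi|_0\le w^{Cm}\,\overline{\mathcal S},\qquad\text{where}\quad \overline{\mathcal S}=\E\Big[\mathbf 1_{\mathrm{quiet}}\sum_{e\subset B}|\mathcal S_e(D\phi)|\Big].
\]
\end{claim}

Assume the claim for now. The derivative of $\Delta$ in the variables of $B$ is at most $\poly(|\nabla\theta|_{B'}+\eps|F|+|\nabla O|)$. A log-concave law satisfies the $L^1$ Poincar\'e inequality with constant comparable to the diameter of its support~\cite{KLS}. Applying it to truncated squares bounds $\E\min(|\Delta-\Delta_*|^2,1)$ by $\poly$ times the local entropy remainder and the last term of the lemma. Here $\Delta_*$ is the value of $\Delta$ at a typical point.

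If that bound exceeds $w^{-Cm}$, if $|\Delta_*|\ge n_1/2$, or if $|F|\ge\eps^{-1/2}$ with probability at least $1/4$, the lemma follows at once. Otherwise we may choose the typical point so that $y$ is nearly rigid there. Then $\Delta_*=D\phi+O(\eps\poly|\Delta_*|)$ on $B(x,2R)$ for some $\phi$. If the probability of being active exceeds $w^{-Cm}$, the active term bounds $|\Delta_*|_0$. If not, Claim~\ref{claimStiff} bounds it, since $\mathcal S_e$ is bounded and Lipschitz. This proves Lemma~\ref{lemAbsorb}.

\begin{proof}[Proof of Claim~\ref{claimStiff}]
\emph{A shell of good blocks.}
In a block that is not bad, all gaps lie in $[\sigma_*,11\beta_*]$, where $\sigma_*=e^{-11\beta_*}\gg\sigma$. Moving one of its inner vertices by $\sigma_*/2$ along its force turns an inactive configuration into a quiet one, and multiplies the weight by $e^{|\mathsf l_z|\sigma_*/2}$. So with probability at least $1/2$ the configuration is inactive and all these vertices have $|\mathsf l_z|\le C(\log m)/\sigma_*$.

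Take $x$ together with the bad centers joined to it by steps of length at most $r_1/3$ through bad centers. A maximal $3w$-separated subset containing $x$ has at most $m$ points, so it has at most $w^{Cm}$ possible values. Let $D$ be the union of the balls of radius $r_1/4$ about these points, with its cavities filled in. Then $\partial D$ is connected, and no center within $r_1/20$ of it is bad. We can therefore fix $D$ so that the forces near $\partial D$ obey the bound above, and so that with probability at least $w^{-Cm}$ the configuration is inactive and has no bad center near $\partial D$. Call this event $\mathcal E$.

\emph{Each edge of the shell can become tight.}
Let $e$ be within $r_1/40$ of $\partial D$, place it at the origin, and let $u\in\mathcal E$. Let $u^w$ be a symmetric average of $u$ at scale $w$. By Jensen's inequality for $\psi$, its gaps lie in $[\gamma_0,1/\gamma_0]$, where $\gamma_0$ depends only on $d$. By Lemma~\ref{lemKorn}, $|u^w-u|\le w^{d+3}$. Choose a cutoff $\chi$ equal to $1$ on $B(0,w)$, supported in $B(0,r_1/50)$, with $|\nabla\chi|\le2w^{-d-4}(\chi+\sigma_*)$. The gaps of $u+\chi(u^w-u)$ are at least
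\[
(1-\chi)\sigma_*+\chi\gamma_0-C(\chi+\sigma_*)/w\ge\sigma_*/2 .
\]
Next add a dilation that increases the gaps near $e$ by $10/\gamma_0$, cut off slowly in $\log|z|$ inside $B(0,w)$. Then move one end of $e$ toward the other until $g_e=0$. Distinct minimal vectors meet at an angle of at least $60^\circ$, so all other nearby gaps stay above $\sigma_*/2$.

The result is quiet. It was obtained by moving a number of vertices depending only on $w$, each by a distance depending only on $w$, against forces $O(\log m)$. Comparing volumes, with probability at least $w^{-Cm}/\poly$ the configuration is quiet and $e$ is an isolated tight edge with $|g_e|\le\sigma_1/2$. There $|\mathcal S_e(D\phi)|\ge c|D_e\phi|$. Thus $|D_e\phi|\le w^{Cm}\overline{\mathcal S}$ on the shell. Since $\partial D$ is connected, Lemma~\ref{lemKorn} lets us subtract an infinitesimal rigid motion so that $|\phi|\le\delta:=w^{Cm}\overline{\mathcal S}$ within $r_1/50$ of $\partial D$.

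\emph{The inside of the shell.}
Let $\phi'$ equal $\phi$ at the points of $D$ farther than $r_1/60$ from $\partial D$, and $0$ elsewhere. Put $\mathsf s=\max|\phi'|$ and consider the lines $u+t\phi'$. There is a family of lines, of total probability at least $w^{-Cm}$, that meet $\mathcal E$ and on which the conditional probability of being active is at most $w^{-m}$.

On such a line the energy $\mathsf V(t)$ is convex, with $\mathsf V''\le\poly\mathsf s^2$. The inactive set has length at most $\poly/\mathsf s$ and is far from the ends of the line. So $\mathsf V$ rises by $1$ within distance $\poly/\mathsf s$ of its minimum. Therefore $\mathsf V'$ varies by at least $\mathsf s/\poly$ on an interval where the density is at least $\mathsf s/\poly$. The active part of the line is negligible, and we obtain
\[
s^{-1}\,\E\big[\mathbf 1_{\mathrm{inactive}}\,(\mathsf V'(t+s)-\mathsf V'(t))\big]\ge\mathsf s^2/\poly .
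\]
The difference quotient on the left is $\sum_eD_e\phi'\,\mathcal S_e(D\phi')$. No tight cluster crosses $\partial D$ anywhere on the line, and $|D\phi'-D\phi|\le C\delta$ in $D$. So $\mathcal S_e(D\phi')=\mathcal S_e(D\phi)+O(\poly\delta)$ for the edges that contribute. Averaging over the lines gives $\mathsf s\le w^{Cm}\overline{\mathcal S}$. Since $\phi'=\phi$ near $x$, the claim follows.
\end{proof}

\end{document}
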